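\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\pp}{\mathfrak p}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\title{Heights of rational points on almost all cubic and quintic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for almost all integers $n$, every rational point of infinite order on the curve $y^2=x^3+Dn^2$ has canonical height at least $(\log n)^{1+\log(3/2)-\varepsilon}$. The previously known bounds are of order $\log n$. The same result holds for cubic twists of abelian varieties, and for quintic twists with a smaller exponent. The proof combines small points on many different twists into a point which is divisible by a large power of $1-\zeta$, and whose quotient is too small to exist. We deduce that a positive proportion of the integers are sums of two rational cubes, but only with denominators exceeding any fixed power of the integer. As a second application, we prove that the least zero of a soluble ternary cubic form is not bounded by any power of its coefficients.
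\end{abstract}

\section{Introduction}

Fix an integer $D\neq0$, and for $n\geq1$ let $E_{D,n}$ be the elliptic curve $y^2=x^3+Dn^2$. These curves are the cubic twists of $E_{D,1}$. The case $D=-432$ is that of the curves $u^3+v^3=n$, which have been studied since Fermat, Euler and Sylvester. We write $\hh$ for the canonical height and put
\[\lambda_D(n):=\min\{\hh(P):P\in E_{D,n}(\QQ)\text{ of infinite order}\},\]
with $\lambda_D(n)=\infty$ when the rank is $0$. In rank $1$ this is, up to normalization, the regulator. The Birch and Swinnerton-Dyer conjecture then suggests that its product with the order of the Tate--Shafarevich group is usually $n^{1/3+o(1)}$. As with the regulator and the class number of a real quadratic field, the difficulty is to separate the two factors.

Lang conjectured that the height of a point of infinite order is at least a constant times the logarithm of the minimal discriminant. Silverman \cite{sil84} proved this in families of twists, so that
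\begin{equation}\label{eq:lang}
\lambda_D(n)\gg\log n\qquad(n\text{ cubefree}).
\end{equation}
Sharp constants for the curves $y^2=x^3+b$ were given by Voutier and Yabuta \cite{vy}. The order of magnitude in \eqref{eq:lang} is attained when $D=-432$ and $n$ is a sum of two integer cubes, but it should be far from the truth for a typical $n$. Le Boudec \cite{lb1,lb2} conjectured, for quadratic twists and for the family of all elliptic curves, that the lowest point of infinite order almost always has height at least $H^{1/12-\varepsilon}$, where $H$ is the naive height of the curve. In our family this would read $\lambda_D(n)\geq n^{1/3-\varepsilon}$. What he could prove is of logarithmic size. For instance, he obtained the bound $(7/24-\varepsilon)\log H$ for almost all elliptic curves. Zhao \cite{zhao} considered the same question for Mordell curves.

For Pell's equation $t^2-du^2=1$, the corresponding logarithmic barrier was passed only recently. After work of Hooley \cite{hooley} and others, Diao \cite{diao} showed that the fundamental solution $\varepsilon_d$ satisfies
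\[\log\varepsilon_d\gg\frac{(\log d)^{3/2}}{(\log\log d)^{1/2}}\]
for almost all $d$. We explain in Section \ref{sec:diff} why his method does not carry over to our curves. To our knowledge, it was not known whether $\lambda_D(n)/\log n$ is unbounded on the twists of positive rank. We prove that it tends to infinity along a set of density one, and that it does so at least as fast as a power of $\log n$. The argument uses little about elliptic curves, so we present it for abelian varieties.

\subsection{Setting and main statement}

Let $\ell$ be an odd prime, $\zeta$ a primitive $\ell$-th root of unity, and
\[\OO:=\ZZ[\zeta],\qquad\varpi:=1-\zeta,\qquad\gamma_\ell:=\tfrac12\,\ell^{2/(\ell-1)}.\]
Let $K$ be a number field containing $\zeta$ and put $G:=\Gal(\overline K/K)$. Let $A$ be an abelian variety over $K$ together with a unital embedding $\OO\to\End_K(A)$. Let $\hh$ be the N\'eron--Tate height attached to a symmetric ample line bundle on $A$. For an integer $n\geq1$ we define the character
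\[\chi_n:G\to\OO^\times,\qquad\chi_n(\sigma):=\sigma(n^{1/\ell})/n^{1/\ell}.\]
The group of $K$-rational points of the twist of $A$ by $n$ is identified with
\[A_n(K):=\{P\in A(\overline K):\sigma P=\chi_n(\sigma)P\text{ for all }\sigma\in G\}.\]
We let $\lambda_A(n)$ be the least height of a point of infinite order in $A_n(K)$, and $\lambda_A(n)=\infty$ if there is none. For example, if $A$ is the Jacobian of a curve $y^\ell=f(x)$, then $A_n(K)$ is the Mordell--Weil group of the Jacobian of $ny^\ell=f(x)$.

Throughout, ``almost all'' means all outside a set of natural density $0$, and $\omega(n)$ is the number of distinct prime factors of $n$. Our main result is the following.

\begin{theo}\label{theo:main}
Let $\ell\in\{3,5\}$, let $A$ be as above and let $\varepsilon>0$. Then for almost all $n\geq1$,
\[\lambda_A(n)\geq(\log n)^{1+\log\gamma_\ell-\varepsilon}.\]
Here $1+\log\gamma_3=1+\log(3/2)=1.405\ldots$ and $1+\log\gamma_5=1+\log(\sqrt5/2)=1.111\ldots$
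\end{theo}

For elliptic curves over $\QQ$ this gives:

\begin{coro}\label{coro:elliptic}
Fix $D\neq0$ and $\varepsilon>0$. Then for almost all $n\geq1$,
\[\lambda_D(n)\geq(\log n)^{1+\log(3/2)-\varepsilon}.\]
\end{coro}

Theorem \ref{theo:main} will follow from a count of the twists with a small point, among integers whose prime factors are well spread. For $0<\eta<1/4$, let $\mathcal N_\eta(x,y,k)$ be the set of integers $n\leq x$ with $\omega(n)\leq(\log\log x)^2$ for which there are distinct primes $p,q_1,\dots,q_k$, each dividing $n$ exactly once, such that
\begin{equation}\label{eq:ladder}
p\geq y,\qquad\log q_j\geq2^j(\log x)^{2\eta}\quad(1\leq j\leq k).
\end{equation}

\begin{theo}\label{theo:count}
Let $\ell$ be an odd prime and let $A$ be as above. There is a constant $c>0$ with the following property. Fix $0<\eta<1/4$ and let $x$ be large. Then for all $y\geq\log x$ and all positive multiples $k\leq\log\log x$ of $\ell-1$,
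\[\#\{n\in\mathcal N_\eta(x,y,k):\lambda_A(n)\leq c\,\gamma_\ell^{\,k}\log y\}\leq x\exp(-(\log x)^\eta).\]
\end{theo}

\begin{rema}
Here is the origin of the constant $\gamma_\ell$.
\begin{enumerate}
\item If many twists have a small point, then all the vertices of many multiplicative cubes $m\cdot\{q_1,q_1'\}\cdots\{q_k,q_k'\}$ have one.
\item The $2^k$ points attached to such a cube are orthogonal. The height of their alternating sum is therefore $2^k$ times their average height.
\item For a suitable cube, this sum can be divided by $\varpi^k$ without leaving the kernel of reduction at a large prime factor of $m$. This divides the height by $\ell^{2k/(\ell-1)}$.
\end{enumerate}
The third point is the main one. Relations between cohomology classes along cubes of twists, found by an iterated pigeonhole argument, are due to Smith \cite{smith1,smith2}, who uses them to study Selmer groups. We need none of his theorems. The counting of cubes goes back to Erd\H os \cite{erdos}. The use of ramification to bound heights from below is classical; see \cite{sil84,ad,sil04}.
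\end{rema}

\begin{rema}
Theorem \ref{theo:main} is far from the conjectured power of $n$, and it says nothing about prime $n$. For $\ell\geq7$ we have $\gamma_\ell<1$ and we gain nothing over the logarithmic bound. We do not treat the sextic twists $y^2=x^3+n$.
\end{rema}

\subsection{The size of representations as a sum of two cubes}

Alp\"oge, Bhargava and Shnidman \cite[(1.1)]{abs} proved that the integers which are sums of two rational cubes have lower density at least $2/21$. We show that almost all of them have only very large representations.

\begin{theo}\label{theo:cubes}
Let $\varepsilon>0$. For almost all $n\geq1$, every solution of $a^3+b^3=nc^3$ in integers with $c\geq1$ satisfies
\begin{equation}\label{eq:denominator}
c\geq\exp\left((\log n)^{1+\log(3/2)-\varepsilon}\right).
\end{equation}
In particular, the positive integers $n$ for which this equation has a solution with $c\geq1$, and all such solutions satisfy \eqref{eq:denominator}, have lower density at least $2/21$.
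\end{theo}

\subsection{The least zero of a ternary cubic form}

For an integral form $F$, let $\|F\|$ be the largest absolute value of its coefficients. Cassels \cite{cassels} proved that an isotropic quadratic form in $s$ variables has a non-trivial zero of size $O_s(\|F\|^{(s-1)/2})$. Browning, Dietmann and Elliott \cite{bde} obtained a bound polynomial in $\|F\|$ for cubic forms in at least $17$ variables. We refer to Masser \cite{masser} for a discussion of such search bounds. For cubic forms in three variables, no polynomial bound exists.

\begin{theo}\label{theo:search}
Let $\varepsilon>0$. There are infinitely many non-singular cubic forms $F\in\ZZ[U,V,W]$ which have a zero in $\ZZ^3\setminus\{0\}$, and such that every such zero satisfies
\[\max(|U|,|V|,|W|)\geq\exp\left((\log\|F\|)^{1+\log(3/2)-\varepsilon}\right).\]
\end{theo}

\section{On the differences between Pell's equation and our context}\label{sec:diff}

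The whole height of a real quadratic unit comes from the archimedean places. A solution of Pell's equation therefore gives a rational point extremely close to a parabola, and this is what the determinant method of \cite{diao} exploits. The height of a point on an elliptic curve may instead come from the primes dividing its denominator, and these change unpredictably from one twist to the next. The local information that we do have is at the primes dividing $n$. In this section we record it, together with the lower bound for the height that it implies.

We first make some normalizations, which are in force until the end of Section \ref{sec:count}. Replacing $K$ by a finite extension enlarges the groups $A_n(K)$. We may therefore assume that the line bundle is defined over $K$, and that $G$ acts trivially on the finite $\FF_\ell$-vector space
\[B:=\{P\in A(\overline K):\varpi P=0\}.\]
The heights attached to two symmetric ample bundles agree up to bounded factors. We may thus replace our bundle by a power of the product of its pullbacks under $1,\zeta,\dots,\zeta^{\ell-1}$. It is then very ample, and the height pairing $\langle\cdot,\cdot\rangle$ is invariant under $\zeta$ and under $G$. We use it to embed $A$ in a projective space over $K$, with the origin at $(1:0:\dots:0)$. The absolute logarithmic Weil height $h$ satisfies
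\begin{equation}\label{eq:weil}
|\hh-h|\leq C_0\quad\text{on }A(\overline K).
\end{equation}
These standard facts can be found in \cite[Part B]{hs}.

Fix a finite set $S$ of rational primes which contains $\ell$ and the primes ramified in $K$. We take it so large that, away from $S$, the Zariski closure of $A$ is an abelian scheme. Let $\pp$ be a finite prime of $\overline K$ not lying above $S$. We write $I_\pp\subset G$ for its inertia group and $A^1_\pp\subset A(\overline K)$ for the kernel of reduction modulo $\pp$. This kernel is an $\OO$-module, and
\begin{equation}\label{eq:inertia}
\sigma A^1_\pp=A^1_{\sigma\pp}\quad(\sigma\in G),\qquad\tau P-P\in A^1_\pp\quad(\tau\in I_\pp,\ P\in A(\overline K)).
\end{equation}
Let $p$ be the rational prime below $\pp$. The character $\chi_n$ is trivial on $I_\pp$ if $p\nmid n$. It maps $I_\pp$ onto the group of $\ell$-th roots of unity if $p\,\|\,n$.

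For a squarefree integer $r>1$ with no prime factor in $S$, let $\Omega_r$ be the set of primes of $\overline K$ dividing $r$, and put
\[A^1_r:=\bigcap_{\pp\in\Omega_r}A^1_\pp.\]
This is an $\OO$-module which is stable under $G$.

\begin{lemm}\label{lemm:kernel}
Let $p\notin S$ be a prime with $p\,\|\,n$, and let $P\in A_n(K)$. Then $\varpi P\in A^1_p$.
\end{lemm}
\begin{proof}
Given $\pp\in\Omega_p$, choose $\tau\in I_\pp$ with $\chi_n(\tau)=\zeta$. Then $\varpi P=P-\tau P$ lies in $A^1_\pp$ by \eqref{eq:inertia}.
\end{proof}

\begin{lemm}\label{lemm:height}
Let $L$ be a field generated over $K$ by the $\ell$-th roots of finitely many integers, and let $p\notin S$ be a prime. Every non-zero point $Q\in A(L)\cap A^1_p$ satisfies
\[\hh(Q)\geq\frac{\log p}\ell-C_0.\]
\end{lemm}
\begin{proof}
The inertia groups of $L/K$ above $p$ are tame, hence cyclic, and they are killed by $\ell$. As $p$ is unramified in $K$, each prime $\mathfrak P$ of $L$ above $p$ has ramification index at most $\ell$ over $\QQ$.

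We may write $Q=(1:x_1:x_2:\cdots)$, where every $x_j$ has positive valuation at every such $\mathfrak P$. Since $Q\neq0$, some $x_j$ is non-zero, and
\[h(Q)\geq h(x_j)=h(1/x_j)\geq\frac1{[L:\QQ]}\sum_{\mathfrak P\mid p}\log N\mathfrak P\geq\frac{\log p}\ell.\]
The lemma now follows from \eqref{eq:weil}.
\end{proof}

Applied to a single twist, these two lemmas give only a logarithmic bound. What matters for us is that Lemma \ref{lemm:height} is uniform in $L$, so that it applies to combinations of points coming from many twists.

\section{Definitions and lemmata}

\begin{lemm}\label{lemm:orthogonal}
If $\chi_m\neq\chi_n$, then $A_m(K)$ and $A_n(K)$ are orthogonal for the height pairing.
\end{lemm}
\begin{proof}
Choose $\sigma\in G$ with $\xi:=\chi_m(\sigma)/\chi_n(\sigma)\neq1$. For $P\in A_m(K)$ and $Q\in A_n(K)$, the invariance of the pairing gives
\[\langle P,Q\rangle=\langle\sigma^jP,\sigma^jQ\rangle=\langle\xi^jP,Q\rangle.\]
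Summing over $0\leq j<\ell$ gives $\ell\langle P,Q\rangle=0$.
\end{proof}

\begin{lemm}\label{lemm:division}
If $\pp$ does not lie above $S$, then multiplication by $\varpi$ is a bijection of $A^1_\pp$.
\end{lemm}
\begin{proof}
The isogeny $\varpi$ has degree a power of $\ell$, so it is \'etale away from $S$. Hence reduction modulo $\pp$ maps $B$ bijectively onto the kernel of $\varpi$ on the reduced variety. In particular $B\cap A^1_\pp=0$, which is the injectivity. If $Q\in A^1_\pp$ and $\varpi R=Q$ with $R\in A(\overline K)$, then $R$ has the same reduction as some $b\in B$. Thus $R-b\in A^1_\pp$, and $\varpi(R-b)=Q$.
\end{proof}

For $Q\in A^1_\pp$ we let $R_\pp(Q)$ be the unique point of $A^1_\pp$ with $\varpi R_\pp(Q)=Q$. A point $Q\in A^1_r$ is divisible by $\varpi$ in $A^1_r$ exactly when $R_\pp(Q)$ does not depend on $\pp\in\Omega_r$. We now measure the failure of this condition.

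Let $\mathcal F_r$ be the group of all functions $\Omega_r\to B$, modulo the constant functions. The group $G$ acts on it by $(\sigma g)(\pp):=g(\sigma^{-1}\pp)$. Given $Q\in A^1_r$, choose any $R\in A(\overline K)$ with $\varpi R=Q$. We define $[Q]\in\mathcal F_r$ to be the class of the function
\[g_Q(\pp):=R_\pp(Q)-R.\]
This class does not depend on the choice of $R$.

\begin{lemm}\label{lemm:class}
The map $Q\mapsto[Q]$ is a $G$-equivariant homomorphism $A^1_r\to\mathcal F_r$ with kernel $\varpi A^1_r$.
\end{lemm}
\begin{proof}
Each $R_\pp$ is additive, and the description of the kernel was noted above. By \eqref{eq:inertia} we have $R_\pp(\sigma Q)=\sigma R_{\sigma^{-1}\pp}(Q)$. Since $G$ acts trivially on $B$, it follows that
\[R_\pp(\sigma Q)-\sigma R=\sigma\bigl(g_Q(\sigma^{-1}\pp)\bigr)=g_Q(\sigma^{-1}\pp),\]
that is, $[\sigma Q]=\sigma[Q]$.
\end{proof}

Let $\Sigma$ be a finite set of rational primes containing $S$ and the prime factors of $r$. Consider the functions $\Omega_r\to B$ which are fixed by some open subgroup of $G$, and by $I_{\mathfrak l}$ for every finite prime $\mathfrak l$ of $\overline K$ not above $\Sigma$. Their classes form a $G$-submodule of $\mathcal F_r$, which we call $\VV_{r,\Sigma}$.

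\begin{lemm}\label{lemm:hom}
There is a constant $C_1$, depending only on $A$ and $K$, with the following property. Let $W$ be a finite-dimensional $\FF_\ell$-vector space on which $G$ acts through a finite $\ell$-group. Then
\[\#\Hom_G(W,\VV_{r,\Sigma})\leq\exp\left(C_1|\Sigma|\dim W\right).\]
\end{lemm}
\begin{proof}
The module $W$ has a composition series whose factors are $\FF_\ell$ with trivial action. As $\Hom_G$ is left exact, it is enough to show that $\VV_{r,\Sigma}$ has at most $\exp(C_1|\Sigma|)$ elements fixed by $G$.

Let $g$ be a function representing such an element. For every $\sigma\in G$, the function $\sigma g-g$ is a constant $\phi(\sigma)\in B$. The map $\phi:G\to B$ is a continuous homomorphism, unramified outside $\Sigma$, and it depends additively on the class of $g$.

By Kummer theory, a continuous homomorphism $G\to\FF_\ell$ unramified outside $\Sigma$ corresponds to a class in $K^\times/K^{\times\ell}$ whose valuations outside $\Sigma$ are divisible by $\ell$. By the unit theorem, the number of these classes is at most $h_K\ell^{[K:\QQ](|\Sigma|+1)}$, where $h_K$ is the class number. Hence there are $\exp(O(|\Sigma|))$ possibilities for $\phi$.

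If $\phi=0$, then $g$ is constant on the orbits of $G$ in $\Omega_r$. These orbits correspond to the primes of $K$ dividing $r$, so there are at most $[K:\QQ]\,|\Sigma|$ of them. This leaves $\exp(O(|\Sigma|))$ possibilities for $g$, and the lemma follows.
\end{proof}

Finally, we need to know that typical integers belong to the sets $\mathcal N_\eta(x,y,k)$.

\begin{lemm}\label{lemm:anatomy}
Fix $0<\eta<1/4$. Let $1\leq k\leq(1-3\eta)\log\log x$ and $y=\exp((\log x)^{1-\eta})$. Then all but $o(x)$ of the integers $n\leq x$ belong to $\mathcal N_\eta(x,y,k)$, as $x\to\infty$.
\end{lemm}
\begin{proof}
Put $\LL:=\log x$, and let $\omega_u(n)$ be the number of primes $q\mid n$ with $\log q>\LL^u$. For fixed $0<u<1$, the Tur\'an--Kubilius inequality \cite[Chapter III.3]{tenenbaum} and Mertens' theorem give
\[\sum_{n\leq x}\bigl(\omega_u(n)-(1-u)\log\LL\bigr)^2\ll x\log\LL.\]
We apply this to the finitely many multiples $u$ of $\eta/4$ in $(0,1)$. Since $\omega_u(n)$ is non-increasing in $u$, all but $o(x)$ integers $n\leq x$ satisfy
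\begin{equation}\label{eq:omega}
\omega_u(n)\geq(1-u-\eta/2)\log\LL\qquad\text{for all }0<u<1.
\end{equation}
Discarding $o(x)$ further integers, we may assume that $\omega(n)\leq(\log\LL)^2$, and that no prime $q$ with $\log q\geq\LL^{2\eta}$ divides $n$ twice.

Let $p_1>p_2>\cdots$ be the prime factors of $n$. For $1\leq s\leq k+1$, we take $u=1-\eta/2-s/\log\LL$ in \eqref{eq:omega}. This shows that $p_s$ exists and that
\[\log p_s>e^{-s}\LL^{1-\eta/2}.\]
Put $p:=p_1$ and $q_j:=p_{k+2-j}$ for $1\leq j\leq k$. For large $x$ we have $p\geq y$ and
\[\log q_j>e^{j-2-k}\LL^{1-\eta/2}\geq e^{j-2}\LL^{5\eta/2}\geq2^j\LL^{2\eta}.\]
Thus \eqref{eq:ladder} holds, and each of these primes divides $n$ exactly once.
\end{proof}

\section{The sum $\sum\pm P_{\mathbf v}$ over a cube of twists}

The next proposition is the key to the proof. When a prime factor $q$ of the twisting parameters varies, the obstruction to dividing by $\varpi$ stays in a small set which does not depend on $q$.

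\begin{prop}\label{prop:few}
Let $m_1,\dots,m_N$ be positive integers, and let $r>1$ be squarefree with no prime factor in $S$. Let $\Sigma$ consist of $S$ and the prime factors of $rm_1\cdots m_N$. Let $\mathcal Q$ be the set of points $Q$ for which there exist a prime $q\notin\Sigma$ and an integer $i\geq0$ with
\begin{equation}\label{eq:Q}
Q\in A^1_{qr},\qquad\varpi^iQ\in A_{qm_1}(K)+\dots+A_{qm_N}(K).
\end{equation}
Then $\mathcal Q$ meets at most $\exp(C_1N|\Sigma|)$ classes of $A^1_r/\varpi A^1_r$.
\end{prop}
\begin{proof}
Put $\psi(\sigma):=(\chi_{m_1}(\sigma),\dots,\chi_{m_N}(\sigma))\in\OO^N$, and let $\Lambda$ be the $\OO$-span of $\psi(G)$. We let $\sigma\in G$ act on $\Lambda$ as coordinatewise multiplication by $\psi(\sigma)$. Then $W:=\Lambda/\varpi\Lambda$ is an $\FF_\ell$-vector space of dimension at most $N$, on which $G$ acts through a finite $\ell$-group. It does not depend on $Q$ or on $q$.

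Let $Q$, $q$ and $i$ satisfy \eqref{eq:Q}. We will construct a $G$-homomorphism $W\to\VV_{r,\Sigma}$ which sends the class of $(1,\dots,1)$ to $[Q]$. By Lemmas \ref{lemm:class} and \ref{lemm:hom}, this proves the proposition.

Suppose that $\sum_\sigma a_\sigma\psi(\sigma)=0$, where the sum is finite and $a_\sigma\in\OO$. Since $\chi_{qm_j}=\chi_q\chi_{m_j}$, the operator $\theta:=\sum_\sigma a_\sigma\chi_q(\sigma)^{-1}\sigma$ kills each group $A_{qm_j}(K)$. Hence $\varpi^i\theta Q=0$. But $\theta Q\in A^1_r$, so $\theta Q=0$ by Lemma \ref{lemm:division}. There is therefore a well-defined $\OO$-linear map
\begin{equation}\label{eq:f}
f:\Lambda\to A^1_r,\qquad f(\psi(\sigma))=\chi_q(\sigma)^{-1}\sigma Q.
\end{equation}
For $\tau\in G$ and $z\in\Lambda$ we have $f(\psi(\tau)z)=\chi_q(\tau)^{-1}\tau f(z)$. Moreover $\chi_q(\tau)\equiv1\pmod\varpi$. By Lemma \ref{lemm:class}, the map $z\mapsto[f(z)]$ thus induces a $G$-homomorphism $W\to\mathcal F_r$. It sends $(1,\dots,1)$ to $[Q]$, and its image is spanned by the conjugates of $[Q]$. It remains to check that $[Q]\in\VV_{r,\Sigma}$.

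Let $\mathfrak l$ be a finite prime of $\overline K$ not above $\Sigma$; it may lie above $q$. Let $\tau\in I_{\mathfrak l}$ and put $\xi:=\chi_q(\tau)$. We have $\psi(\tau)=\psi(1)$, so \eqref{eq:f} gives $\tau Q=\xi Q$. We claim that
\begin{equation}\label{eq:tauR}
\tau R=\xi R\qquad\text{whenever }\varpi R=Q.
\end{equation}
Indeed, the point
\[\tau R-\xi R=(\tau R-R)+(1-\xi)R\]
is killed by $\varpi$. The first term on the right lies in $A^1_{\mathfrak l}$ by \eqref{eq:inertia}. If $\mathfrak l\nmid q$, then $\xi=1$ and the second term vanishes. If $\mathfrak l\mid q$, the second term is an $\OO$-multiple of $\varpi R=Q$, which lies in $A^1_{\mathfrak l}$ by \eqref{eq:Q}. In both cases $\tau R-\xi R\in B\cap A^1_{\mathfrak l}=0$, as claimed.

Now let $\pp\in\Omega_r$. By \eqref{eq:tauR} and \eqref{eq:inertia},
\[R_\pp(Q)=\xi^{-1}\tau R_\pp(Q)\in A^1_{\tau\pp},\]
so that $R_{\tau\pp}(Q)=R_\pp(Q)$. Hence $g_Q$ is fixed by $I_{\mathfrak l}$. The same computation, with $1$ in place of $\xi$, shows that $g_Q$ is fixed by the open subgroup of $G$ which fixes all the solutions of $\varpi R=Q$. Therefore $[Q]\in\VV_{r,\Sigma}$.
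\end{proof}

We now use this proposition once for each direction of a cube.

\begin{prop}\label{prop:cube}
Let $m\geq1$, let $p\notin S$ be a prime with $p\,\|\,m$, and let $k$ be a positive multiple of $\ell-1$. Put
\[w:=C_1(|S|+\omega(m)+2k)+1.\]
Let $0<\delta\leq1$, and let $Y_1,\dots,Y_k$ be integers with
\begin{equation}\label{eq:Y}
\log Y_j\geq2^j\bigl(\log(1/\delta)+jw\bigr)\qquad(1\leq j\leq k).
\end{equation}
Let $\mathcal Z\subset\prod_j(Y_j,2Y_j]$ be a set of at least $\delta Y_1\cdots Y_k$ tuples, each consisting of $k$ distinct primes which lie outside $S$ and do not divide $m$. Suppose that $T$ is a real number with $\lambda_A(mq_1\cdots q_k)\leq T$ for all $(q_1,\dots,q_k)\in\mathcal Z$. Then
\[T\geq\frac{\gamma_\ell^{\,k}}4\left(\frac{\log p}\ell-C_0\right).\]
\end{prop}
\begin{proof}
For $\mathbf v=(q_1,\dots,q_k)\in\mathcal Z$ put $n_{\mathbf v}:=mq_1\cdots q_k$. Choose a point of infinite order and height at most $T$ in $A_{n_{\mathbf v}}(K)$, and let $P_{\mathbf v}$ be its multiple by $\varpi$. By Lemma \ref{lemm:kernel} and the triangle inequality,
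\begin{equation}\label{eq:Pv}
P_{\mathbf v}\in A_{n_{\mathbf v}}(K)\cap A^1_{pq_1\cdots q_k},\qquad0<\hh(P_{\mathbf v})\leq4T.
\end{equation}

For $0\leq i\leq k$, consider tuples
\[\mathbf c=(q_1,q_1',\dots,q_i,q_i';q_{i+1},\dots,q_k)\]
with $q_j\neq q_j'$ for $j\leq i$. The \emph{vertices} of $\mathbf c$ are the $2^i$ tuples of length $k$ obtained by keeping one of $q_j,q_j'$ for each $j\leq i$. We call $\mathbf c$ an \emph{$i$-cube} if all its vertices lie in $\mathcal Z$. The entries of an $i$-cube are pairwise distinct, because any two entries with different indices occur together in some vertex. We put
\[P(\mathbf c):=\sum_{\mathbf v}\pm P_{\mathbf v},\]
where $\mathbf v$ runs over the vertices and the sign is $+$ exactly when $\mathbf v$ has an even number of primed entries. We say that the $i$-cube $\mathbf c$ is \emph{good} if
\[P(\mathbf c)=\varpi^iQ(\mathbf c)\quad\text{for some }Q(\mathbf c)\in A^1_{pq_{i+1}\cdots q_k}.\]
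Define $\delta_i$ so that the number of good $i$-cubes is $\delta_iY_1^2\cdots Y_i^2Y_{i+1}\cdots Y_k$. We prove by induction that $\delta_i>0$ and
\begin{equation}\label{eq:delta}
\log(1/\delta_i)\leq2^i\bigl(\log(1/\delta)+iw\bigr)\qquad(0\leq i\leq k).
\end{equation}
Every $0$-cube is good by \eqref{eq:Pv}, so this holds for $i=0$.

Assume \eqref{eq:delta} for some $i<k$. Fix all the entries other than $q=q_{i+1}$, and call this choice $\mathbf u$. There are at most
\[U:=Y_1^2\cdots Y_i^2Y_{i+2}\cdots Y_k\]
possible choices. Let $a(\mathbf u)$ be the number of primes $q$ which complete $\mathbf u$ to a good $i$-cube $\mathbf c_q$, so that $\sum_{\mathbf u}a(\mathbf u)=\delta_iUY_{i+1}$.

Suppose that $a(\mathbf u)>0$. The integers $n_{\mathbf v}$ attached to the vertices of $\mathbf c_q$ are $qm_1,\dots,qm_N$, where $N=2^i$ and the $m_j$ depend only on $\mathbf u$. We apply Proposition \ref{prop:few} with $r=pq_{i+2}\cdots q_k$. The corresponding set $\Sigma$ does not contain $q$, and $|\Sigma|\leq|S|+\omega(m)+2k$. The points $Q(\mathbf c_q)$ therefore lie in at most
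\[M:=\tfrac12\exp(2^iw)\]
classes modulo $\varpi A^1_r$. If two primes $q\neq q'$ give the same class, then
\[P(\mathbf c_q)-P(\mathbf c_{q'})=\varpi^i\bigl(Q(\mathbf c_q)-Q(\mathbf c_{q'})\bigr)\in\varpi^{i+1}A^1_r.\]
This says that $\mathbf u$ and the pair $(q,q')$ form a good $(i+1)$-cube. By the Cauchy--Schwarz inequality, the number of such ordered pairs is at least $a(\mathbf u)^2/M-a(\mathbf u)$. Summing over $\mathbf u$ and using the Cauchy--Schwarz inequality again, we find that
\[\delta_{i+1}\geq\frac{\delta_i^2}M-\frac{\delta_i}{Y_{i+1}}.\]
By \eqref{eq:delta} and \eqref{eq:Y},
\[\log(2M/\delta_i)\leq2^i\bigl(\log(1/\delta)+(i+1)w\bigr)\leq\log Y_{i+1}.\]
Hence $\delta_{i+1}\geq\delta_i^2/(2M)=\delta_i^2\exp(-2^iw)$, which gives \eqref{eq:delta} for $i+1$.

In particular there is a good $k$-cube $\mathbf c$. Since $\varpi^{\ell-1}/\ell$ is a unit of $\OO$, we can write
\[P(\mathbf c)=\ell^{k/(\ell-1)}Q\quad\text{with }Q\in A^1_p.\]
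If $\mathbf v\neq\mathbf v'$ are vertices of $\mathbf c$, some entry of $\mathbf v$ divides $n_{\mathbf v}$ exactly once and does not divide $n_{\mathbf v'}$. Thus $\chi_{n_{\mathbf v}}\neq\chi_{n_{\mathbf v'}}$, and Lemma \ref{lemm:orthogonal} gives $\hh(P(\mathbf c))=\sum_{\mathbf v}\hh(P_{\mathbf v})$. With \eqref{eq:Pv}, this yields
\begin{equation}\label{eq:upper}
0<\hh(Q)\leq\ell^{-2k/(\ell-1)}\cdot2^k\cdot4T=4T\gamma_\ell^{-k}.
\end{equation}

Let $L$ be the field generated over $K$ by the $\ell$-th roots of the $2^k$ integers $n_{\mathbf v}$. If $\sigma\in G$ fixes $L$, it fixes $P(\mathbf c)$. Then $\sigma Q-Q$ is a point of $A^1_p$ killed by $\varpi^k$, and so it vanishes by Lemma \ref{lemm:division}. Hence $Q\in A(L)$. Comparing \eqref{eq:upper} with Lemma \ref{lemm:height} completes the proof.
\end{proof}

\section{The number of twists with a small point}\label{sec:count}

\begin{proof}[Proof of Theorem \ref{theo:count}]
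With the normalizations of Section \ref{sec:diff}, we show that $c=1/(5\ell)$ is admissible. Put $\LL:=\log x$ and $T:=c\gamma_\ell^{\,k}\log y$. Suppose that more than $x\exp(-\LL^\eta)$ integers $n\in\mathcal N_\eta(x,y,k)$ satisfy $\lambda_A(n)\leq T$.

For each of them, choose primes $p,q_1,\dots,q_k$ as in \eqref{eq:ladder}. These lie outside $S$ when $x$ is large. Let $Y_j$ be the power of $2$ with $Y_j<q_j\leq2Y_j$, and put $m:=n/(q_1\cdots q_k)$. There are at most $(2\LL)^k$ possibilities for $(Y_1,\dots,Y_k)$. For each of these, there are at most $x/(Y_1\cdots Y_k)$ possibilities for $m$. As $(2\LL)^k\leq\exp(\LL^\eta)$ for large $x$, some choice of $(Y_1,\dots,Y_k,m)$ is shared by at least $\delta Y_1\cdots Y_k$ of our integers, where
\[\delta:=\exp(-2\LL^\eta).\]

Let $\mathcal Z$ be the set of the corresponding tuples $(q_1,\dots,q_k)$, and let $p$ be the prime chosen for any one of these integers. Then $p\,\|\,m$ and $p\geq y$, and no entry of a tuple in $\mathcal Z$ divides $m$. In the notation of Proposition \ref{prop:cube} we have $kw\ll(\log\LL)^3$. Thus, for large $x$,
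\[2^j\bigl(\log(1/\delta)+jw\bigr)\leq3\cdot2^j\LL^\eta\leq2^j\LL^{2\eta}-\log2\leq\log Y_j,\]
which is \eqref{eq:Y}. The proposition now gives
\[\frac{\log y}{5\ell}\geq\frac14\left(\frac{\log y}\ell-C_0\right).\]
Since $y\geq\log x$, this is false for large $x$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix $0<\eta<\min(1/4,\varepsilon/4)$ and let $x$ be large. Let $k$ be the largest multiple of $\ell-1$ not exceeding $(1-3\eta)\log\log x$, and put $y:=\exp((\log x)^{1-\eta})$. By Lemma \ref{lemm:anatomy} and Theorem \ref{theo:count}, all but $o(x)$ integers $n\leq x$ satisfy
\[\lambda_A(n)>c\gamma_\ell^{\,k}\log y\gg(\log x)^{1-\eta+(1-3\eta)\log\gamma_\ell}.\]
For $\ell\in\{3,5\}$ we have $0<\log\gamma_\ell<1$. The exponent on the right is then larger than $1+\log\gamma_\ell-\varepsilon$, and the theorem follows.
\end{proof}

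\begin{proof}[Proof of Corollary \ref{coro:elliptic}]
Take $\ell=3$, $K=\QQ(\zeta)$ and $A=E_{D,1}$, with $\zeta$ acting by $(x,y)\mapsto(\zeta x,y)$. The map
\begin{equation}\label{eq:iso}
(x,y)\mapsto(xn^{-2/3},y/n)
\end{equation}
is an isomorphism $E_{D,n}\to A$ over $\overline\QQ$, so it preserves the canonical height. Since $\chi_n^{-2}=\chi_n$, it sends $E_{D,n}(\QQ)$ into $A_n(K)$. Hence $\lambda_D(n)\geq\lambda_A(n)$, and Theorem \ref{theo:main} applies.
\end{proof}

In the last two sections, the canonical height on an elliptic curve is the one attached to the divisor $(O)$. An isogeny of degree $d$ multiplies it by $d$. On the fixed curve $E_{D,1}$ it differs from $\frac12h(x)$ by a bounded amount. So \eqref{eq:iso} shows that, for $n\geq2$,
\begin{equation}\label{eq:naive}
\hh(P)\leq\tfrac12h(x)+O_D(\log n)\qquad\text{for }P=(x,y)\in E_{D,n}(\QQ).
\end{equation}

\section{Representations as a sum of two cubes}

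\begin{proof}[Proof of Theorem \ref{theo:cubes}]
We may assume that $\varepsilon<\log(3/2)$. We may also assume that $n$ is neither a cube nor twice a cube. Then $E_{-432,n}(\QQ)$ is torsion-free \cite[Exercise 10.19]{aec}.

Let $a^3+b^3=nc^3$ with $c\geq1$. Then $a+b>0$ and $(a+b)^3\leq4(a^3+b^3)$, so that $a+b\leq12nc$. The point
\[P:=\left(\frac{12nc}{a+b},\frac{36n(a-b)}{a+b}\right)\]
lies on $E_{-432,n}$ and has infinite order. By \eqref{eq:naive},
\[\lambda_{-432}(n)\leq\hh(P)\leq\tfrac12\log c+O(\log n).\]
Corollary \ref{coro:elliptic}, applied with $\varepsilon/2$, now gives \eqref{eq:denominator} for almost all $n$. The last assertion follows from the lower density $2/21$ proved in \cite{abs}, since $n$ is a sum of two rational cubes if and only if $-n$ is.
\end{proof}

\section{Ternary cubic forms without small zeros}

The form $a^3+b^3-nc^3$ has the small zero $(1,-1,0)$, so Theorem \ref{theo:search} is not a restatement of Theorem \ref{theo:cubes}. We use the classical descent by $3$-isogeny to pass to a covering on which no rational point lies above a torsion point.

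\begin{proof}[Proof of Theorem \ref{theo:search}]
We may assume that $\varepsilon<\log(3/2)$. By \cite{abs} and Corollary \ref{coro:elliptic}, there are infinitely many $n$ for which $E_{-432,n}(\QQ)$ has positive rank and
\begin{equation}\label{eq:both}
\min\bigl(\lambda_{16}(n),\lambda_{-432}(n)\bigr)\geq(\log n)^{1+\log(3/2)-\varepsilon/2}.
\end{equation}
Fix such an $n$. Among the rational points of infinite order on the two curves $E_{16,n}$ and $E_{-432,n}$, let $P$ be one of least canonical height. The curve containing $P$ is
\[E:y^2=x^3+dt^2,\qquad(d,t)=(1,4n)\text{ or }(-3,12n).\]
Take $\ell=3$. The quotient of a curve $y^2=x^3+e$ by the kernel of $\varpi$ is $y^2=x^3-27e$. So the quotient of $E$ by this kernel is isomorphic over $\QQ$ to the other of our two curves.

If $d=1$, let $\mathcal R:=\ZZ\times\ZZ$ and $\sqrt d:=(1,-1)$. If $d=-3$, let $\mathcal R:=\ZZ[\zeta]$. In both cases a bar denotes the non-trivial ring automorphism of $\mathcal R$. Write $P=(x_0/z_0^2,y_0/z_0^3)$ with integers $x_0,y_0,z_0$ and $\gcd(y_0,z_0)=1$. We have $x_0\neq0$, since $P$ does not have order $3$. Put
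\[\alpha:=y_0+t\sqrt d\,z_0^3,\qquad\text{so that}\qquad\alpha\bar\alpha=x_0^3.\]
A maximal ideal of $\mathcal R$ containing $\alpha$ and $\bar\alpha$ contains $2y_0$ and $2t\sqrt d\,z_0^3$, and hence contains $6t$. By unique factorization in $\ZZ$ or in $\ZZ[\zeta]$, we can write $\alpha=\beta\xi_0^3$, where $\beta,\xi_0\in\mathcal R$ and $\beta$ divides $(6t)^2$. Then $\beta\bar\beta=b^3$ with $b:=x_0/(\xi_0\bar\xi_0)$. In particular $b$ is an integer and $b\ll n^2$.

Let $e_1,e_2$ be a fixed $\ZZ$-basis of $\mathcal R$. Put $\xi:=Ue_1+Ve_2$ and $\bar\xi:=U\bar e_1+V\bar e_2$, and define
\[F(U,V,W):=\frac{\beta\xi^3-\bar\beta\bar\xi^3}{\sqrt d}-2tW^3.\]
This is an integral cubic form with $n\ll\|F\|\ll n^2$. After a linear change of variables over $\overline\QQ$, it is diagonal with non-zero coefficients. So $F=0$ is a non-singular curve $C$ of genus $1$ and $j$-invariant $0$. The pair $(\xi_0,z_0)$ gives a point $Z\in C(\QQ)$. The formulae
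\[x=\frac{b\,\xi\bar\xi}{W^2},\qquad y=\frac{\beta\xi^3+\bar\beta\bar\xi^3}{2W^3}\]
define a morphism $\pi:C\to E$ over $\QQ$ with $\pi(Z)=P$. Its degree is $3$. Indeed, in the diagonal coordinates, $y$ determines one affine coordinate up to a cube root of unity, and $x$ then determines the other.

We claim that $\pi(Z')$ has infinite order for every $Z'\in C(\QQ)$. Suppose that $\pi(Z')$ is a torsion point, and take $Z'$ as the origin of $C$. Then $\pi-\pi(Z')$ is an isogeny of degree $3$ defined over $\QQ$. Its dual $E\to C$ is an isogeny of degree $3$ between curves of $j$-invariant $0$. The elements of norm $3$ in $\ZZ[\zeta]$ are the associates of $\varpi$, so the dual has the same kernel as $\varpi$. Therefore $C$ is isomorphic over $\QQ$ to one of our two curves. But the point $Z$ on it has canonical height $\hh(P)/3>0$, which contradicts the choice of $P$. This proves the claim.

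Now let $(U,V,W)\in\ZZ^3\setminus\{0\}$ be a zero of $F$. The points of $C$ with $W=0$ are mapped to the origin of $E$, so the claim shows that $W\neq0$. By \eqref{eq:naive},
\[\hh\bigl(\pi(U:V:W)\bigr)\leq\log\max(|U|,|V|,|W|)+O(\log n).\]
By the claim, the left-hand side is at least the right-hand side of \eqref{eq:both}. Since $\log\|F\|\asymp\log n$, the required bound holds when $n$ is large. Finally $\|F\|\to\infty$ with $n$, so we obtain infinitely many forms.
\end{proof}

\end{document}
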